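\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\roman*)}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\HE}{\mathrm{HE}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\trf}{\mathrm{trf}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\circled}[1]{\textcircled{\scriptsize #1}}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
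\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{history}{Historical remark}

\begin{document}

\title{Stable homology of handlebodies below the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable homology of the diffeomorphism groups of handlebodies of odd dimension at least nine whose handles have any fixed index between three and the middle dimension. The main tool is a multirelative disjunction theorem for discs with free boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V_g^{d,k}=\natural^g(S^k\times D^{d-k})$ be the $d$-dimensional handlebody with $g$ trivial handles of index $k$. We write $\Diff_D(V_g^{d,k})$ for the group of diffeomorphisms that fix a neighbourhood of a disc $D=D^{d-1}$ in the boundary; the rest of the boundary is free to move. The vertical tangent bundle of the universal $V_g^{d,k}$-bundle lifts to the $k$-connected cover $\BO(d)\langle k\rangle$. Combined with the Becker--Gottlieb transfer, this gives maps
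\[
\BDiff_D(V_g^{d,k})\lra Q_0\big(\BO(d)\langle k\rangle_+\big)
\]
to the base component of $Q(-)=\Omega^\infty\Sigma^\infty(-)$, compatible with increasing $g$. Botvinnik and Perlmutter \cite{BP} showed that these maps compute the stable homology when $d=2k+1\ge9$. We prove that the index need not be tied to the dimension.

\begin{bigthm}\label{thm:main}
If $d=2n+1\ge9$ and $3\le k\le n$, then the map
\[
\hocolim_{g\to\infty}\BDiff_D(V_g^{d,k})\lra Q_0\big(\BO(d)\langle k\rangle_+\big)
\]
is an isomorphism on integral homology.
\end{bigthm}

\begin{rem}\
\begin{enumerate}
\item Theorem~\ref{thm:main} is a case of a result for all $k$-connected tangential structures (Theorem~\ref{thm:theta}). For example, the moduli spaces of framed handlebodies have the stable homology of $Q_0S^0$ for all these $d$ and $k$.
\item The case $k=n$ is the theorem of \cite{BP}, which we use as an input.
\item We do not settle the problem for even $d$, or for $k\le2$. Our comparison of index $k$ with index $k+1$ holds in dimensions of either parity (Theorem~\ref{thm:compare}), but for even $d$ we lack a first value of $k$ to start from.
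\end{enumerate}
\end{rem}

\begin{bigcor}\label{cor:rational}
For $d$ and $k$ as above, the rational cohomology of $\hocolim_g\BDiff_D(V_g^{d,k})$ is a polynomial algebra on the transfers of the non-constant monomials in the Pontryagin classes $p_i$ with $k/4<i\le n$.
\end{bigcor}

\begin{history}
The theorem of \cite{BP} is an analogue for manifolds with free boundary of results of Madsen--Weiss \cite{MW} and Galatius--Randal-Williams \cite{GRW}. Lobo Fernandes \cite{LF} extended it to triads, again with handles of index $n$. Away from the middle dimension, Perlmutter \cite{Perlmutter} proved homological stability for $\Diff_D(V_g^{d,k})$ when $k$ is larger than about $d/3$. We know of no earlier identification of the stable homology for any $3\le k<n$.
\end{history}

\subsection*{Surgery by multiple disjunction}
Handles of index $k+1$ are removed by deleting their cocores. To do this in families one needs a contractible space of choices, and the usual source of such spaces is general position. This is of no use here, because the cocores have dimension $d-k-1>d/2$. What is really required, however, is only that certain cubes of spaces of disjoint cocores are $0$-cartesian (see Section~\ref{sec:contractible}).

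The disjunction theorem of Goodwillie--Klein \cite{GK} falls short of this by about the dimension of the cocores. We close the gap with the method that Goodwillie, Krannich, and Kupers \cite{GKK} devised for the stability of concordance embeddings: prove a multirelative estimate for arcs, and then spread it to discs by a delooping trick and a double induction that starts from the weak estimate. The outcome is Theorem~\ref{thm:free}, which allows parametrised surgery on cocores up to codimension three.

\section{The theorem with tangential structures and some preliminaries}

Homology has integral coefficients. We round corners and suppress contractible choices, such as the thickness of tubular neighbourhoods.

\subsection{Cubical diagrams}
Our conventions are those of \cite{CalcII}. A cube of spaces is \emph{$c$-cartesian} if the map from its initial vertex to the homotopy limit of the others is $c$-connected; \emph{$c$-cocartesian} is defined dually. A map of $r$-cubes is viewed as an $(r+1)$-cube. The following is in \cite[Section~1]{CalcII}.

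\begin{lem}\label{lem:cubes}
Let $X\to Y$ be a map of cubes.
\begin{enumerate}
\item If $Y$ and $X\to Y$ are $c$-cartesian, then so is $X$.
\item $X\to Y$ is $c$-cartesian if and only if the cube of homotopy fibres over each point of the initial vertex of $Y$ is $c$-cartesian.
\item A composite of $c$-cartesian maps of cubes is $c$-cartesian.
\end{enumerate}
\end{lem}

We also use the higher Blakers--Massey theorems \cite[Theorems 2.5, 2.6]{CalcII}.

\begin{thm}[Goodwillie]\label{thm:BM}
Let $X$ be an $r$-cube and $c$ a monotone function on the non-empty sets $T$ of directions. Let $\mu$ be the minimum of $\sum_\alpha c(T_\alpha)$ over all partitions $\{T_\alpha\}$ of the set of directions.
\begin{enumerate}
\item If each $T$-face containing the initial vertex is $c(T)$-cocartesian, then $X$ is $(\mu+1-r)$-cartesian.
\item If each $T$-face containing the terminal vertex is $c(T)$-cartesian, then $X$ is $(\mu-1+r)$-cocartesian.
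\end{enumerate}
\end{thm}

\subsection{Statement of the main theorem}
Fix $d\ge7$ and a pointed map $\theta\colon B\to\BO(d)$ with $B$ connected. A \emph{$\theta$-structure} on a $d$-manifold is a lift of its tangent classifier to $B$; for a $(d-1)$-manifold we first add a trivial line. A \emph{$\theta$-embedding} is a codimension $0$ embedding with a path between the two resulting $\theta$-structures on the source. The basepoint of $B$ gives $\bfR^d$, $\bfR^{d-1}$, and their codimension $0$ submanifolds a \emph{standard} $\theta$-structure.

For $2\le a\le b\le d-3$, let $\cP[a,b]$ be the class of manifolds built from $D^d$ by attaching handles of indices in $[a,b]$. By Smale's theorem \cite{Smale}, $W\in\cP[a,b]$ if and only if $W$ and $\partial W$ are simply connected, $\widetilde H_i(W)=0$ for $i<a$, and $H^i(W)=0$ for $i>b$. We write $\cM_m$ for the moduli space of $\theta$-manifolds $V\in\cP[m,m]$ with a $\theta$-embedding $D\hookrightarrow\partial V$. Boundary connected sum with $V_1^{d,m}\subset\bfR^d$ defines a map $\sigma\colon\cM_m\to\cM_m$.

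\begin{lem}\label{lem:pi0}
If $2\le m<d/2$ and $B$ is $m$-connected, then every component of $\cM_m$ contains one of the standard $V_g^{d,m}\subset\bfR^d$.
\end{lem}

\begin{proof}
The attaching spheres of $V$ form an unlink by general position, so $V$ is a boundary connected sum of $D^{d-m}$-bundles over $S^m$. Since $B$ is $m$-connected, the $\theta$-structure comes from a framing. As $d-m>m$, the bundles are therefore trivial. Moreover $\pi_m\mathrm{O}(d-m)\to\pi_m\mathrm{O}(d)$ is onto, so twisting the handles makes the framing standard.
\end{proof}

The Becker--Gottlieb transfer of the universal bundle, followed by its map to $B$, is a map $\trf\colon\cM_m\to Q(B_+)$. It carries $\sigma$ to a translation, up to homotopy.

\begin{thm}\label{thm:theta}
If $d=2n+1\ge9$, $3\le m\le n$, and $B$ is $m$-connected, then
\[
\trf\colon H_*(\cM_m)[\sigma^{-1}]\lra H_*(Q(B_+))
\]
is an isomorphism.
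\end{thm}

The case $m=n$ is \cite[Theorem A*]{BP}. The map used there is the parametrised Pontryagin--Thom construction for manifolds with boundary, which is the transfer (compare \cite{Genauer,RS}).

\subsection{Previous disjunction results}
Let $M$ be a compact $e$-manifold with disjoint neat submanifolds $N_1,\dots,N_r$, where $r\ge1$. For $J\subseteq\{1,\dots,r\}$ put $M_J=M\setminus\bigcup_{a\notin J}N_a$. Let $R$ be a compact manifold with an embedding of a part $\partial_0R$ of its boundary into $\partial M_\varnothing$, and let $\E(R,M_J)$ be the space of embeddings extending it. Write $p$ and $q_a$ for the handle dimensions of $R$ and $N_a$ relative to their parts in $\partial M$, and put $\Sigma=\sum_a(e-q_a-2)$.

\begin{thm}[Goodwillie--Klein]\label{thm:GK}
Assume $p,q_a\le e-3$.
\begin{enumerate}
\item The cube $\E(R,M_\bullet)$ is $(1-p+\Sigma)$-cartesian.
\item If $R$ is an arc with both ends fixed, then the map from $\E(R,M_\bullet)$ to the corresponding cube of spaces of immersions is $(e-3+\Sigma)$-cartesian.
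\end{enumerate}
\end{thm}

Part (i) is \cite[Theorem A]{GK}. For (ii), one cuts two holes in the arc and applies the version of (i) that also removes pieces of the source; see \cite[Section 2.5]{GKK}. This gives a $(3-e+2(e-3)+\Sigma)$-cartesian cube, and the homotopy limit of the three spaces of punctured arcs is the space of immersions.

\begin{cor}\label{cor:low}
Consider $p+1\ge2$ manifolds of dimension $d-1$ and handle dimension at most $l\le(d-1)/2$, relative to disjointly embedded parts of their boundaries. The cube of spaces of disjoint $\theta$-embeddings of subcollections of them into a $(d-1)$-manifold is $0$-cartesian if $p\ge2$ or $2l<d-1$.
\end{cor}

\begin{proof}
Without $\theta$-structures, take fibres over the embeddings of the last $p$ manifolds. By Theorem~\ref{thm:GK} the cube is $(1-l+p(d-l-3))$-cartesian, and this number is non-negative in the stated cases. The $\theta$-structures are independent data on the $p+1$ manifolds, so they do not affect the estimate.
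\end{proof}

\subsection{From disjunction to contractibility}\label{sec:contractible}
The faces of a $p$-simplex make a semi-simplicial space $X_\bullet$ into a $(p+1)$-cube with initial vertex $X_p$ and terminal vertex a point. The homotopy limit of the non-initial vertices is the matching space $M_pX$. Thus $X_p\to M_pX$ is onto on $\pi_0$ exactly when this cube is $0$-cartesian.

\begin{lem}\label{lem:cone}
Let $X_\bullet\to U_\bullet$ be a map to a semi-simplicial set such that each $X_p\to M_pX\times_{M_pU}U_p$ is onto on $\pi_0$. Suppose that every map from a finite semi-simplicial set $K$ to $U_\bullet$ extends over some finite $K'\supseteq K$ with contractible realisation. Then $|X_\bullet|$ is contractible. The second hypothesis holds if each $U_p$ is a point.
\end{lem}

\begin{proof}
Replace $X_\bullet$ by a Reedy fibrant semi-simplicial object in simplicial sets. The maps in the statement become surjective Kan fibrations. Hence, for each $q$, the map $X_{\bullet,q}\to U_\bullet$ has the right lifting property for inclusions of finite semi-simplicial sets. Every finite subcomplex of $X_{\bullet,q}$ therefore factors through a contractible one, so $|X_{\bullet,q}|$ is contractible. Now realise in $q$. For the last claim take $K'$ to be the cone on $K$.
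\end{proof}

Next let $Z$ be a contravariant functor from finite sets and injections to spaces, with $Z(\varnothing)=\ast$. We call the points of $Z(J)$ \emph{systems}, and say that a point of $Z(J\sqcup J')$ exhibits its two restrictions as \emph{disjoint}. Suppose that the systems in certain components are declared \emph{complete}, so that any system containing a complete one is complete.

\begin{lem}\label{lem:systems}
Assume that every cube $J\mapsto Z(J\sqcup J_0)$ of dimension at least $2$ is $0$-cartesian, that a complete system exists, and that each complete system is disjoint from another complete one. Then the $\infty$-category $\Pi$ of complete systems and inclusions has contractible classifying space.
\end{lem}

\begin{proof}
Let $z$ be complete or empty. Write $X_p(z)$ for the space of $(p+1)$-tuples of ordered complete systems that are disjoint from each other and from $z$. It is non-empty for $p=0$. For $p\ge1$, fix the sizes of the systems and ignore completeness for a moment. The resulting $(p+1)$-cube is a composite of cubes as in the hypothesis, so it is $0$-cartesian. Taking fibres over $z$ and imposing completeness of each entry are base changes. Hence $|X_\bullet(z)|$ is contractible by Lemma~\ref{lem:cone}.

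Let $\mathcal R$ be the $\infty$-category of pairs of $z\in\Pi$ and a simplex $x$ of $X_\bullet(z)$. Then $|\mathcal R|=\hocolim_z|X_\bullet(z)|$, so the projection $|\mathcal R|\to|\Pi|$ is an equivalence. Writing $\bar x$ for the union of the entries of $x$, the inclusions $z\subseteq z\cup\bar x\supseteq\bar x$ show that this projection factors up to homotopy through $|X_\bullet(\varnothing)|\simeq\ast$.
\end{proof}

\section{Multiple disjunction for discs with free boundary}\label{sec:free}

Let $W$ be a compact $d$-manifold with $\partial W=\partial_0W\cup\partial_1W$, and let $2\le j\le d-3$. We call $W$ \emph{$j$-good} if $W$ and $\partial_1W$ are simply connected and $H_i(W,\partial_1W)=0$ for $i<j$. By duality, the last condition follows from $H^i(W,\partial_0W)=0$ for $i>d-j$.

A \emph{disc} in $W$ is a neat embedded disc with boundary in $\partial_1W$. A \emph{half-disc} of dimension $i$ is a neat submanifold $\Delta=D^{i-1}\times[0,1]$ whose top $D^{i-1}\times\{1\}$ lies in $\partial_1W$ and whose remaining boundary lies in $\partial_0W$. We write $\HE(\Delta,W)$ for the space of embeddings of $\Delta$ as a half-disc that agree with the inclusion near $\Delta\cap\partial_0W$. If $W=M\times[0,1]$ and $\partial_1W=M\times\{1\}$, these are concordance embeddings.

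Let $N$ be a disc or half-disc of dimension at most $j$. When we delete a tubular neighbourhood of $N$, the new boundary is counted as part of $\partial_0$. One recovers $W$ from $(W\setminus N)\cup\partial_1W$ by attaching at most one cell, of dimension $d$. So the square of inclusions
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\partial_1W\setminus N&\lra&\partial_1W\\
\downarrow&&\downarrow\\
W\setminus N&\lra&W
\end{array}
\end{equation}
is $(d-1)$-cocartesian. Its horizontal maps are $2$-connected by general position. In particular $W\setminus N$ is $j$-good if $W$ is.

\begin{thm}\label{thm:free}
Let $W$ be $j$-good, $\Delta$ a half-disc of dimension $i\le j$, and $N_1,\dots,N_r$ discs or half-discs of dimension at most $j$, all pairwise disjoint. If $r\ge1$, then the $r$-cube $\HE(\Delta,W_\bullet)$ is $(j-i+r)$-cartesian.
\end{thm}

The proof follows the plan of \cite[Sections 3.1 and 3.3]{GKK}. Note that $\Sigma\ge r$ whenever Theorem~\ref{thm:GK} is applied to the $N_a$, or to their intersections with $\partial_1W$.

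\subsection{The case of an arc}
Suppose that $i=1$. Both $\HE(\Delta,W_J)$ and its analogue for immersions fibre over $\partial_1W_J$ by taking the free endpoint. By Theorem~\ref{thm:GK}~(ii) and Lemma~\ref{lem:cubes}~(ii), the map from the cube of embeddings to the cube of immersions is $(d-3+r)$-cartesian. Since $d-3\ge j-1$, it suffices to treat immersions.

By Smale--Hirsch theory, the space of immersions maps to the space of paths from the fixed endpoint to $\partial_1W_J$, with homotopy fibres that do not depend on $J$. This path space is the homotopy fibre of $\partial_1W_J\to W_J$. We are thus reduced to showing that the $(r+1)$-cube $\partial_1W_\bullet\to W_\bullet$ is $(j-1+r)$-cartesian.

Label the new direction by $0$. Theorem~\ref{thm:BM}~(i) applies with
\[
c(\{a\})=2,\qquad c(\{0\})=j-1,\qquad c(\{0,a\})=d-1\qquad(1\le a\le r),
\]
by \eqref{eq:square} and the goodness of $W_\varnothing$. For all other $T$ we may take $c(T)=\infty$, since $\partial_1W_\bullet$ and $W_\bullet$ are strongly cocartesian. We get $\mu=\min(j-1+2r,\,d-3+2r)=j-1+2r$, so the cube is $(j-1+r)$-cartesian.

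\subsection{The case of a half-disc}
Keeping $j$ fixed, consider the following statement about all configurations as in Theorem~\ref{thm:free}.
\begin{itemize}
\item[$(\bfH_{i,c})$] If $\dim\Delta=i$, then $\HE(\Delta,W_\bullet)$ is $(c-i+r)$-cartesian.
\end{itemize}
We need $(\bfH_{i,j})$, and have just proved $(\bfH_{1,j})$. Restriction to the top is a map $\HE(\Delta,W_\bullet)\to\E(D^{i-1},\partial_1W_\bullet)$ whose cubes of fibres have the form $\E(D^i,W_\bullet)$. Applying Theorem~\ref{thm:GK}~(i) to the base and to the fibres gives $(\bfH_{i,1})$. It remains to deduce $(\bfH_{i,c})$ from $(\bfH_{i-1,c})$ and $(\bfH_{i,c-1})$.

Cut $\Delta$ into two halves $\Delta_\pm$ along the half-disc $\Delta'=D^{i-2}\times[0,1]$. The space of embeddings of either half, with no condition along $\Delta'$, is contractible because it is a space of collars. The square of restriction maps from $\Delta$ to $\Delta_\pm$ to $\Delta'$ therefore gives a map
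\begin{equation}\label{eq:scan}
\HE(\Delta,W_\bullet)\lra\Omega\HE(\Delta',W_\bullet).
\end{equation}
As in \cite[Section 2.6]{GKK}, it can also be computed as the map between the fibres of two parallel edges of this square. Let $W'$ be the complement of a tubular neighbourhood of $\Delta'$; it is $j$-good and contains $\Delta_\pm$ as half-discs. By isotopy extension, \eqref{eq:scan} is equivalent to
\[
\HE(\Delta_+,W'_\bullet\setminus\Delta_-)\lra\HE(\Delta_+,W'_\bullet).
\]
This is a cube as in Theorem~\ref{thm:free} with the additional half-disc $N_{r+1}=\Delta_-$. By $(\bfH_{i,c-1})$ it is $((c-1)-i+(r+1))$-cartesian. By $(\bfH_{i-1,c})$, the target of \eqref{eq:scan} is $(c-i+r)$-cartesian. Lemma~\ref{lem:cubes}~(i) now gives $(\bfH_{i,c})$, and Theorem~\ref{thm:free} follows.

\subsection{The case of a disc}
A \emph{handle} of index $d-j$ in a $\theta$-manifold $W$ is a $\theta$-embedding of $D^{d-j}\times D^j$ with $D^{d-j}\times\partial D^j$ in $\partial_1W$. Let $Z(J)$ be the space of disjoint handles labelled by $J$.

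\begin{cor}\label{cor:handles}
If $W$ is $j$-good, then each cube $J\mapsto Z(J\sqcup J_0)$ of dimension $r+1\ge2$ is $r$-cartesian.
\end{cor}

\begin{proof}
Take fibres over all handles but one, and delete those labelled by $J_0$ from $W$. As in Corollary~\ref{cor:low}, we may ignore $\theta$-structures. What remains is the $r$-cube of spaces of a single handle in $W_\bullet$. Restricting the handle to a small half-ball about a boundary point of its cocore maps this to the cube of frame bundles of $\partial_1W_\bullet$, which is $(1+r)$-cartesian by Theorem~\ref{thm:BM}~(i). After deleting the half-ball, each cube of fibres has the form $\HE(\Delta,W_\bullet)$ with $\dim\Delta=j$. (A small boundary-parallel disc serves as $\Delta$.) Now apply Theorem~\ref{thm:free}.
\end{proof}

\section{The proof of the main theorem}

The proof of Theorem~\ref{thm:theta} has four steps. The parity of $d$ matters only in the last.
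\begin{enumerate}[label=\protect\circled{\arabic*}]
\item We show that fixing more of the boundary does not change the stable homology of $\cM_m$.
\item We build a space of manifolds and $(k+1)$-handle attachments, and show that its homotopy type is unchanged if the manifolds are restricted to $\cP[k,k]$ or to $\cP[k+1,k+1]$.
\item We deduce that $\cM_k$ and $\cM_{k+1}$ have the same stable homology.
\item We descend from the middle dimension, and then lower the connectivity of $B$.
\end{enumerate}
The first step is modelled on the stable homological stability theorem of \cite{GRW}. The space in the second is a relative of the homotopy colimit over surgery data in \cite{MW}. The fourth uses Goodwillie's principle of analytic continuation \cite{CalcII}.

\subsection{Fixed parts of the boundary}
In this subsection $3\le m\le(d-1)/2$ and $B$ is $m$-connected. A \emph{base} is a submanifold $P\subset\bfR^{d-1}$ obtained from $D$ by boundary connected sums and disjoint unions with standard, unlinked copies of $S^i\times D^{d-1-i}$ for $1\le i\le m$. Let $\cM_m(P)$ be the moduli space of $V\in\cM_m$ together with an extension of $D\hookrightarrow\partial V$ to a $\theta$-embedding of $P$ such that $H_m(P)\to H_m(V)$ is split injective.

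For such $V$ we set $\partial_0V=P$. Its complement $\partial_1V$ is simply connected by general position, and $H^i(V,P)=0$ for $i>m$. So $V$ is $(d-m)$-good, and consequently $\partial_1V$ is $(m-1)$-connected.

A map commuting with $\sigma$ is \emph{stably $c$-connected} if its relative homology vanishes in degrees $\le c$ after inverting $\sigma$. It is a \emph{stable equivalence} if this holds for all $c$.

\begin{prop}\label{prop:base}
The forgetful map $\cM_m(P)\to\cM_m$ is a stable equivalence for every base $P$.
\end{prop}

By a \emph{resolution} of $\cM_m(P)$ we mean a semi-simplicial space $X_\bullet$ over it, compatible with $\sigma$, whose fibres $X_\bullet(V)$ are such that $\hocolim_g|X_\bullet(\sigma^gV)|$ is contractible. The spectral sequence of a semi-simplicial space gives the following principle.
\begin{itemize}
\item[$(\ast)$] A map $\cM_m(P)\to\cM_m(P')$ is stably $(c+1)$-connected if its composite with $X_p\to\cM_m(P)$ is a stable equivalence for $p=0$ and stably $c$-connected for $p>0$.
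\end{itemize}
In each resolution below, a $p$-simplex consists of $p+1$ disjoint objects attached to $P$ at increasing positions along fixed arcs. The space of positions is contractible.

Let $c_i\in\{-1,0,\dots,\infty\}$ be the largest number such that the forgetful map
\[
\cM_m(P^+)\lra\cM_m(P),\qquad P^+=P\,\natural\,(S^i\times D^{d-1-i}),
\]
is stably $c_i$-connected for all connected bases $P$.

\begin{lem}\label{lem:fill}
We have $c_i\ge c_{i+1}+1$ for $1\le i<m$.
\end{lem}

\begin{proof}
A \emph{filling} in $V\in\cM_m(P^+)$ is a $\theta$-embedded handle $D^{i+1}\times D^{d-2-i}\subset\partial_1V$ that is attached to $P^+$ along a parallel copy of $S^i$. It carries the $\theta$-structure of the standard cancelling handle in $\bfR^{d-1}$. The union of $P^+$ with disjoint fillings $x_0,\dots,x_p$ is a base
\[
P_p\cong P\,\natural\,\big(\natural^p(S^{i+1}\times D^{d-2-i})\big),
\]
whose new spheres are the differences $x_a-x_0$. Put $X_p=\cM_m(P_p)$. The map $X_p\to\cM_m(P)$ is an equivalence for $p=0$ and is stably $c_{i+1}$-connected for $p>0$. By $(\ast)$, we only have to show that $X_\bullet$ is a resolution.

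We first construct a filling. The $\theta$-structure maps $\partial_1V$ to the $m$-connected space $B\times_{\BO(d)}\BO(d-1)$, with $(m-1)$-connected homotopy fibre. So an immersed filling exists by Smale--Hirsch theory. If $2(i+1)<d-1$, general position makes it embedded. The only other possibility is $i+1=m$ and $d=2m+1$, which we call the \emph{critical case}.

Each summand $V_1^{d,m}$ added by $\sigma$ has in its boundary a framed sphere $e$ parallel to the core and a framed meridian $f$, which meet in one point. Both bound framed discs in $\bfR^d$, so summing a filling with copies of them preserves its $\theta$-structure. In the critical case, summing with $e$ and a suitable number of copies of $f$ kills the self-intersection number. The Whitney trick then embeds the filling.

Now pass to the colimit over $\sigma$. Let $U_p$ be the set of tuples $(x_0,\dots,x_p)$ of isotopy classes of fillings that satisfy the following conditions.
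\begin{itemize}
\item If $i+1=m$, the classes $x_a-x_0$ for $a\ge1$ are part of a basis of $H_m(V)/H_m(P)$.
\item In the critical case, the intersection numbers $\lambda(x_a,x_b)$ vanish for $a<b$.
\end{itemize}
The map $X_\bullet(V)\to U_\bullet$ satisfies the first hypothesis of Lemma~\ref{lem:cone}. This is clear for $p=0$. For $p=1$ in the critical case it is the Whitney trick, and in all other cases it is Corollary~\ref{cor:low}.

If $i+1<m$, the second hypothesis holds because any vertex is a cone point. Suppose that $i+1=m$, and consider a finite $K\to U_\bullet$ with vertices $v\mapsto x_v$. Choose a filling $x_\ast$, and new summands with spheres $e_v,f_v$ for each $v$, as well as one more with core $e_\ast$. Put $x'_v=x_v+e_v$. In the critical case $\lambda(x_v,x_v)=0$, since a filling is disjoint from a parallel copy. So the tuples
\[
(x_{v_0},\dots,x_{v_a},x'_{v_a},\dots,x'_{v_p})
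\]
are simplices, and they extend the given map over a prism on $K$. Finally put $y=x_\ast+e_\ast+\sum_vn_vf_v$. In the critical case we choose the integers $n_v$ so that $\lambda(x'_v,y)=0$ for all $v$; otherwise we take $n_v=0$. Then $y$ is an embedded filling, and it cones off the far end of the prism.
\end{proof}

\begin{lem}\label{lem:dual}
We have $c_m\ge c_{m-1}+1$.
\end{lem}

\begin{proof}
Let $P^+=P\,\natural\,(S^m\times D^{d-1-m})$, and write $s\in H_m(V)$ for the class of the new sphere. A \emph{dual} in $V\in\cM_m(P^+)$ is a half-disc of dimension $d-m$ that meets $P^+$ in a slice $\{t\}\times D^{d-1-m}$. Its Poincar\'e dual is a class $u\in H^m(V)$ with $u(s)=1$ that vanishes on $H_m(P)$. Let $U_p$ be the set of $(p+1)$-tuples of such classes that are part of a basis. Let $X_p(V)$ be the space of $(p+1)$-tuples of disjoint duals whose classes lie in $U_p$.

We check the hypotheses of Lemma~\ref{lem:cone}. By handle slides, any $u\in U_0$ is represented by a cocore in some handle decomposition of $V$. General position and the Whitney trick in $\partial V$ arrange that its boundary meets the spine of $P^+$ in a single point, on the new sphere. This gives surjectivity for $p=0$. For $p\ge1$, we take fibres over the last $p$ duals and apply Theorem~\ref{thm:free} with $i=j=d-m$; a parallel copy of the first of them serves as $\Delta$. It is here that $m\ge3$ is essential. For the second hypothesis, add the class dual to the core of a new summand to any vertex. The result cones off a given finite subcomplex. So $X_\bullet$ is a resolution.

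Deleting tubular neighbourhoods of the duals identifies $X_p$ with $\cM_m(P'_p)$, where
\[
P'_p\cong P\,\natural\,\big(\natural^p(S^{m-1}\times D^{d-m})\big)
\]
arises from $P^+$ by removing $p+1$ discs from $S^m$. Indeed, the condition on the classes says exactly that the complement lies in $\cP[m,m]$. The map $\gamma\colon X_p\to\cM_m(P)$ glues the $p+1$ handles back in and then forgets all but $P$.

The forgetful map $\cM_m(P'_p)\to\cM_m(P)$ has a section $\iota$ that places $P'_p$ in a collar of $P$. On stable homology $\iota$ is an isomorphism in degrees $<c_{m-1}$, and in all degrees if $p=0$. The composite $\gamma\iota$ is boundary connected sum with a fixed element of $\cM_m$. Since $\partial P$ is connected, Lemma~\ref{lem:pi0} shows that it is homotopic to $\sigma^{p+1}$. Thus $\gamma$ is stably $c_{m-1}$-connected, and is a stable equivalence for $p=0$. Now apply $(\ast)$.
\end{proof}

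\begin{proof}[Proof of Proposition~\ref{prop:base}]
The two lemmas give $c_m\ge c_m+2$. So $c_m=\infty$, and hence $c_i=\infty$ for all $i$. This proves the claim for connected $P$. In general, let a $p$-simplex consist of $p+1$ disjoint families of $\theta$-embedded $1$-handles in $\partial_1V$, where each family joins every other component of $P$ to the one containing $D$. This is a resolution by Corollary~\ref{cor:low} and Lemma~\ref{lem:cone}. Its space of $p$-simplices is the moduli space for a connected base, so the claim follows from $(\ast)$.
\end{proof}

\subsection{Handle attachments}
From now on $k\ge2$ and $m=k+1\le(d-1)/2$. We model handles of index $m$ on a standard handle in $\bfR^{d-1}\times[0,\infty)$, attached along $S^k\times D^{d-1-k}\subset\bfR^{d-1}$.

Let $\cE_p$ be the moduli space of the following data: a $\theta$-manifold $W_p\in\cP[k,m]$ with $D\hookrightarrow\partial W_p$, finite sets $T_1,\dots,T_p$, and disjoint handles of index $m$ in $W_p$ that avoid $D$ and are labelled by $T=T_1\sqcup\dots\sqcup T_p$. Deleting the handles in $T_{a+1},\dots,T_p$ gives a flag
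\[
W_0\subseteq W_1\subseteq\dots\subseteq W_p,
\]
all of whose terms lie in $\cP[k,m]$ by Smale's criterion. Equivalently, the data consist of $W_0$ and a $\theta$-embedding of the base $P_T=D\sqcup(T\times S^k\times D^{d-1-k})$ into $\partial W_0$. Omitting or repeating a term of the flag makes $\cE_\bullet$ a simplicial space. For $l\in\{k,m\}$, let $\cE^l_\bullet\subset\cE_\bullet$ consist of the flags all of whose terms lie in $\cP[l,l]$.

\begin{prop}\label{prop:surgery}
If $B$ is $k$-connected, then the inclusions $|\cE^k_\bullet|\to|\cE_\bullet|\leftarrow|\cE^m_\bullet|$ are equivalences.
\end{prop}

\begin{proof}
We use Quillen's Theorem A in its form for simplicial spaces \cite[Lemma 1.4.A]{Waldhausen}. For $\cE^k$, it suffices to show that for each flag $W_0\subseteq\dots\subseteq W_q$, the simplicial space of its extensions to the left by a flag in $\cE^k$ has contractible realisation.

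Put $\partial_0W_0=P_T$, and consider systems $z$ of disjoint handles of index $m$ in $W_0$. Call $z$ complete if the duals of its cocores generate $H^m(W_0)$. This is equivalent to the complement of $z$ lying in $\cP[k,k]$. So the simplicial space in question is the nerve of the category of complete systems, up to reversal. The cocores in a handle decomposition form a complete system, and they miss $P_T$ by general position. A complete system is disjoint from a parallel copy. Finally $W_0$ is $(d-m)$-good, so Corollary~\ref{cor:handles} supplies the remaining hypothesis of Lemma~\ref{lem:systems}.

For $\cE^m$ we extend flags to the right instead. Now a system consists of disjoint $\theta$-embeddings of $S^k\times D^{d-1-k}$ into $\partial_1W_0$, and it is complete if it generates $H_k(W_q)$. This is equivalent to the result of attaching the corresponding handles to $W_q$ lying in $\cP[m,m]$. The map $\pi_k(\partial_1W_0)\to H_k(W_q)$ is onto. Since $B$ is $k$-connected, every class in its source is represented by a $\theta$-immersion, and hence by a $\theta$-embedding because $2k<d-1$. So complete systems exist, and Lemma~\ref{lem:systems} applies by Corollary~\ref{cor:low}.
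\end{proof}

\subsection{Comparing adjacent indices}
Let $\Gamma_\bullet$ be the bar construction of the groupoid of finite sets under disjoint union. Remembering only $T_1,\dots,T_p$ gives a map $\cE_\bullet\to\Gamma_\bullet$. Write $F$, $F^k$, and $F^m$ for the homotopy fibres of the maps from $|\cE_\bullet|$, $|\cE^k_\bullet|$, and $|\cE^m_\bullet|$ to $|\Gamma_\bullet|$. The $0$-simplices give maps $\cM_l\to F^l\to F$ for $l\in\{k,m\}$.

We extend the transfer over $F$ as follows. Let $\cS$ be the $\infty$-category of compact parametrised spectra over $B$, so that $A(B)=\Omega|S_\bullet\cS|$. Taking fibrewise suspension spectra of a flag gives a point of $S_{p+1}\cS$. Its quotient by $W_0$ is a flag of sums of $m$-spheres over the basepoint of $B$, indexed by the sets $T_1\sqcup\dots\sqcup T_a$. We obtain a commutative square
\[
\begin{array}{ccc}
\cE_\bullet&\lra&S_{\bullet+1}\cS\\
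\downarrow&&\downarrow\\
\Gamma_\bullet&\lra&S_\bullet\cS.
\end{array}
\]
Since $|S_{\bullet+1}\cS|$ is contractible, this induces a map $F\to A(B)$. Composing with Waldhausen's natural retraction $A(B)\to Q(B_+)$ \cite{WaldhausenII} gives
\begin{equation}\label{eq:trf}
F^k\lra F\lra Q(B_+).
\end{equation}
It is natural in $\theta$ and carries boundary connected sums to translations. On $\cM_k$ and $\cM_m$, the map to $A(B)$ is the parametrised Euler characteristic. By the smooth index theorem \cite[Theorem 8.5]{DWW}, this is the transfer followed by the unit $Q(B_+)\to A(B)$. So the map $F\to Q(B_+)$ restricts to $\trf$ on both spaces.

\begin{thm}\label{thm:compare}
Let $2\le k$ and $m=k+1\le(d-1)/2$, and let $B$ be $m$-connected. There is an isomorphism $H_*(\cM_m)[\sigma^{-1}]\cong H_*(F^k)$. If $k\ge3$, there is also an isomorphism $H_*(\cM_k)[\sigma^{-1}]\cong H_*(F^k)$. Both are compatible with the maps to $H_*(Q(B_+))$.
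\end{thm}

\begin{proof}
By Proposition~\ref{prop:surgery} we have $F^k\simeq F\simeq F^m$. Let $l\in\{k,m\}$ with $l\ge3$. The manifold $V_1^{d,l}$ is joined to the disc by an edge of $\cE_\bullet$, so boundary connected sum with it is homotopic to the identity of $|\cE_\bullet|$. Since it is a map over $|\Gamma_\bullet|$, it induces a self-equivalence $\sigma$ of $F^l$.

The homotopy fibres of $\cE^l_p\to\Gamma_p$ are the spaces $\cM_l(P_T)$. For $l=k$, this uses that all terms of the flag lie in $\cP[k,k]$ if and only if $W_0$ does and $H_k(P_T)\to H_k(W_0)$ is split injective.

We claim that every face map is a stable equivalence on these fibres. By Proposition~\ref{prop:base}, we may check this after forgetting the remaining base. The only face for which anything remains to be shown is the one that attaches the handles in $T_1$. Let $\iota\colon\cM_l\to\cM_l(P_T)$ be boundary connected sum with a fixed element of $\cM_l(P_T)$. The composites of $\iota$ with the forgetful map and with the attaching map are both powers of $\sigma$, by Lemma~\ref{lem:pi0}. The first shows that $\iota$ is a stable equivalence, and the second then proves the claim.

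Now take telescopes over $\sigma$. By the theorem of McDuff and Segal on realisations of homology fibrations \cite{MS} (see also \cite[Section 6]{ERW}), the inclusion of the fibre over a $0$-simplex into the homotopy fibre of the realisation is a homology isomorphism. That is,
\[
H_*(\cM_l)[\sigma^{-1}]\cong H_*(F^l)[\sigma^{-1}]=H_*(F^l).\qedhere
\]
\end{proof}

\subsection{Changing the tangential structure}
Let $d=2n+1\ge9$ and $2\le k<n$. By Theorem~\ref{thm:compare}, Theorem~\ref{thm:theta} for $m=k+1$ is equivalent to the assertion that \eqref{eq:trf} is a homology isomorphism whenever $B$ is $(k+1)$-connected. We write $F^k(B)$ to record the tangential structure, and prove this assertion in three stages.

\subsubsection*{Highly connected structures}
If $B$ is $n$-connected, Theorem~\ref{thm:theta} holds for $m=n$ by \cite{BP}. Applying Theorem~\ref{thm:compare} for $k=n-1,\dots,2$ in turn shows that \eqref{eq:trf} is a homology isomorphism for each of these $k$.

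\subsubsection*{Constant structures}
Next let $Y$ be a $k$-connected pointed space with the constant map to $\BO(d)$. A $\theta$-structure is then a framing together with a map to $Y$. Let $G(Y)$ be the mapping cone of the map of singular chain complexes induced by $F^k(Y)\to Q(Y_+)$. We show that $G(Y)$ is acyclic by downward induction on the connectivity of $Y$. The previous stage starts the induction.

Consider the strongly cocartesian $r$-cube of joins $J\mapsto Y*J$ for $J\subseteq\{1,\dots,r\}$. Its edges are $(k+1)$-connected, so its $t$-dimensional faces are $(1+tk)$-cartesian by Theorem~\ref{thm:BM}~(i). If $K$ is a complex of dimension at most $k$, the $t$-dimensional faces of $\Map_\ast(K,Y*\bullet)$ are therefore $t$-cartesian. By Theorem~\ref{thm:BM}~(ii), this cube is $(2r-1)$-cocartesian. The same holds for $Q((Y*\bullet)_+)$, whose edges are $1$-connected and whose higher faces are $\infty$-cartesian.

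The space $\cE^k_p$ for $Y$ fibres over its framed version with fibres $\Map_\ast(W_0/P_T,Y)$. Here $W_0/P_T$ has the homotopy type of a complex of dimension at most $k$, since the spheres in $P_T$ are part of a basis of $H_k(W_0)$. Homotopy colimits of spaces commute with base change, so $F^k(Y)$ is a homotopy colimit of such mapping spaces over a diagram that does not depend on $Y$. Hence $F^k(Y*\bullet)$ is $(2r-1)$-cocartesian as well.

It follows that the cube of chain complexes $G(Y*\bullet)$ is $r$-cartesian. For $J\ne\varnothing$ the space $Y*J$ is more highly connected than $Y$, so $G(Y*J)$ is acyclic by induction. Thus $G(Y)$ has no homology in degrees below $r$. Since $r$ was arbitrary, $G(Y)$ is acyclic.

\subsubsection*{The general case}
Finally let $B$ be $(k+1)$-connected, and let $Y_\bullet$ be the \v{C}ech nerve of $\ast\to B$. The spaces $Y_q\simeq(\Omega B)^q$ are $k$-connected and their maps to $\BO(d)$ are nullhomotopic, so the previous stage applies to them.

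For a fixed pair $(W_0,P_T)$ as above, every $\theta$-structure relative to $P_T$ comes from a framing, because the pair has relative dimension at most $k$. The spaces of $Y_q$-structures form the \v{C}ech nerve of the map from framings to $\theta$-structures, so their realisation is the space of $\theta$-structures. Taking homotopy colimits gives $|F^k(Y_\bullet)|\simeq F^k(B)$. We also have $|Q((Y_\bullet)_+)|\simeq Q(B_+)$, since $\Omega^\infty$ commutes with realisations of connective spectra. So $F^k(B)\to Q(B_+)$ is the realisation of a levelwise homology isomorphism. This completes the proof of Theorem~\ref{thm:theta}.

\section{Application to diffeomorphism groups}

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:rational}]
Take $B=\BO(d)\langle k\rangle$. The homotopy fibre of $B\to\BO(d)$ has no homotopy groups in degrees $\ge k$, and the pair $(V_g^{d,k},D)$ has cells only in dimension $k$. So the space of $\theta$-structures on $V_g^{d,k}$ relative to $D$ is contractible. Together with Lemma~\ref{lem:pi0}, this gives
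\[
\cM_k\simeq\coprod_{g\ge0}\BDiff_D(V_g^{d,k}).
\]
Theorem~\ref{thm:main} is then the restriction of Theorem~\ref{thm:theta} to one component.

The rational cohomology of $Q_0(B_+)$ is the free graded-commutative algebra on the reduced rational cohomology of $B$. For $d=2n+1$, the rational cohomology of $B$ is the polynomial ring on the classes $p_i$ with $k/4<i\le n$. This proves the corollary.
\end{proof}

\end{document}
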